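\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Kbar}{{\bar K}}
\newcommand{\hhat}{{\hat h}}
\newcommand{\e}{\epsilon}
\newcommand{\gp}{{\mathfrak p}}
\newcommand{\gq}{{\mathfrak q}}
\newcommand{\gP}{{\mathfrak P}}
\newcommand{\Lg}{{\mathfrak g}}
\newcommand{\Lk}{{\mathfrak k}}
\newcommand{\Acal}{{\mathcal A}}
\newcommand{\Ecal}{{\mathcal E}}
\newcommand{\Fcal}{{\mathcal F}}
\newcommand{\Ocal}{{\mathcal O}}
\newcommand{\Pcal}{{\mathcal P}}
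\newcommand{\Tcal}{{\mathcal T}}
\newcommand{\Ycal}{{\mathcal Y}}
\newcommand{\Gar}{G^{\mathrm{ar}}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wt}{\operatorname{wt}}
\renewcommand{\setminus}{\smallsetminus}

\begin{document}

\title[Primitive Divisors and Arboreal Galois Groups]
{Primitive Divisors, Eventual Stability, and an Open Image Theorem
for Arboreal Galois Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f:\PP^1\to\PP^1$ be a map of degree at least two over a number
field $K$, and suppose that some critical point of $f$ has infinite
orbit. Assuming Vojta's conjecture with truncated counting function,
we prove that for every $\beta\in\PP^1(K)$ outside finitely many
forward orbits, the number of Galois orbits on $f^{-n}(\beta)$ is
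bounded independently of $n$. For the same base points we prove that
the Galois group of the tree of preimages of $\beta$ has finite index
in the generic one, unless $f$ belongs to a special class of maps, all
of which have a periodic critical point.
\end{abstract}

\maketitle

\section*{Introduction}

A prime is a \emph{primitive divisor} of a term of a sequence if that
term is the first one it divides. Silverman~\cite{Si13} showed how
Vojta's conjecture with truncated counting function produces primitive
divisors along orbits on varieties of any dimension.

One of the main reasons for wanting such primes comes from Galois
theory. If $c$ is a critical point of a rational function $f$, then
primitive divisors of $f^n(c)-\beta$ supply new ramification in the
splitting field of $f^n(x)-\beta$. It has long been hoped that this
leads to a dynamical version of Serre's open image theorem. A basic
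obstacle is that one must first know that $f^n(x)-\beta$ does not
break into too many factors. Earlier finite index theorems either
assume this or verify it in special families.

We deduce it from Vojta's conjecture
(Conjecture~\ref{conj:vojta}) for all $\beta$ outside finitely many
orbits, and we go on to prove an open image theorem in every degree.
For polynomials over $\QQ$ the result reads as follows.

\begin{theorem}
\label{thm:overQ}
Assume Vojta's conjecture. Let $f\in\QQ[x]$ have degree at least two,
and suppose that some root of $f'$ has infinite forward orbit. There
is a finite set $\Ecal\subset\QQ$ such that for every $b\in\QQ$ outside
$\bigcup_{j\ge0}f^j(\Ecal)$, the following hold for all $n$ with a
constant $C=C(f,b)$.
\begin{enumerate}
\item[\upshape(a)] The polynomial $f^n(x)-b$ has at most $C$
irreducible factors over $\QQ$.
\item[\upshape(b)] If no root of $f'$ is periodic, then
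\[
 \#\Gal\bigl(f^n(x)-b\,/\,\QQ\bigr)\ge
 C^{-1}\,\#\Gal\bigl(f^n(x)-t\,/\,\QQ(t)\bigr).
\]
\end{enumerate}
\end{theorem}

For the general statement, let $K$ be a number field and let
$f\in K(x)$ have degree $d\ge2$. The \emph{postcritical set} $\Pcal$
consists of the points $f^j(c)$ with $c$ critical and $j\ge1$. The pair
$(f,\beta)$ is \emph{eventually stable} if the number of
$\Gal(\Kbar/K)$-orbits on $f^{-n}(\beta)$ is bounded.

The iterated preimages of an indeterminate $t$ form a $d$-ary rooted
tree $\Tcal$. The absolute Galois groups of $\Kbar(t)$ and $K(t)$ act
on it, and their images
\[
 G\subset\Gar\subset\Aut(\Tcal)
\]
are the geometric and arithmetic \emph{iterated monodromy groups}. If
$\beta\in\PP^1(K)\setminus\Pcal$, then specializing $t$ to $\beta$
identifies $\Tcal$ with the tree of preimages of $\beta$. The image of
$\Gal(\Kbar/K)$ is then a closed subgroup $H_\beta\subset\Gar$, the
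\emph{arboreal Galois group}, which is well defined up to conjugacy.

We say that $f$ is of \emph{Kummer type} if some open subgroup of $G$
maps continuously onto $\ZZ_\ell$ for some prime $\ell$. We prove
unconditionally (Theorem~\ref{thm:structure}) that if $\Pcal$ is
infinite, then a map of Kummer type has a periodic critical point
other than a totally ramified fixed point. So Theorem~\ref{thm:overQ}
is contained in our main result.

\begin{theorem}
\label{thm:main}
Assume Vojta's conjecture in dimension at most two. Let $K$ be a
number field, and let $f\in K(x)$ have degree $d\ge2$ and infinite
postcritical set. There is a finite set $\Ecal\subset\PP^1(K)$ such that
every $\beta\in\PP^1(K)$ outside $\bigcup_{j\ge0}f^j(\Ecal)$ has the
following properties.
\begin{enumerate}
\item[\upshape(a)] There is a $\kappa_\beta>0$ such that
\[
 [K(x):K]\ge\kappa_\beta d^n
 \quad\text{for all $n\ge0$ and all $x\in f^{-n}(\beta)$.}
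\]
In particular, $(f,\beta)$ is eventually stable.
\item[\upshape(b)] If $f$ is not of Kummer type, then $H_\beta$ has
finite index in $\Gar$.
\end{enumerate}
\end{theorem}

\begin{remark}
The map $f$ may be decomposable, may have automorphisms, and may have
arbitrary collisions among its critical orbits. The excluded set
contains only $O(\log\log X)$ points of multiplicative height at most
$X$. Some exclusions are unavoidable, namely periodic points,
postcritical points and, in~(b), fixed points of automorphisms of
$f$~\cite{JM}. We do not determine the excluded orbits, so the theorem
falls short of a criterion that applies to every base point.
\end{remark}

\begin{remark}
Two proofs of Vojta's conjecture with truncated counting function for
points of bounded degree were announced in December 2026; see
\cite{OA} and the account in~\cite[\S1]{Le}. We have not checked them,
and we keep the conjecture as an explicit hypothesis. It is the only
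unproved statement that we use.
\end{remark}

The proof of~(a) follows a backward orbit $\beta=x_0,x_1,x_2,\ldots$
with $x_1\notin\PP^1(K)$ through two ranges of $n$. Vojta's conjecture on
curves shows that after a bounded number of steps, the logarithmic
discriminant of $K(x_n)$ is $\gg h(\beta)$. A point of small height can
generate such a field only if its degree is large, and this gives
$[K(x_n):K]\gg d^n$ for $n$ up to a small multiple of $h(\beta)$.

On the other hand, once $d^n$ is large compared with $h(\beta)$,
Vojta's conjecture on $\PP^1\times\PP^1$ shows that $f^n(c)-\beta$ is
almost squarefree. Equidistribution of small points spreads its prime
divisors over all the ramification points of a fixed cover. The
resulting inertia groups prevent a Galois orbit of size $\gg d^n$ from
splitting again. The second range begins near $n=\log_d h(\beta)$, so
the two ranges overlap when $h(\beta)$ is large.

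Sections~\ref{sec:history}--\ref{sec:heights} contain background.
Section~\ref{sec:img} studies the group $G$, Section~\ref{sec:primdiv}
constructs primitive divisors, and Section~\ref{sec:inertia} converts
them into Galois automorphisms. The two parts of
Theorem~\ref{thm:main} are proved in Sections~\ref{sec:stability}
and~\ref{sec:open}, and Section~\ref{sec:questions} raises two
questions.

\section{A Brief History of Arboreal Galois Groups}
\label{sec:history}

The Galois theory of iterates goes back to Odoni~\cite{Od}, and the
finite index problem is surveyed by Jones~\cite{Jo}. The comparison of
$H_\beta$ with the generic group $\Gar$ was formulated in general by
Bridy, Doyle, Ghioca, Hsia, and Tucker~\cite{BDGHT2}.

Gratton, Nguyen, and Tucker~\cite{GNT} obtained squarefree primitive
divisors from the $abc$ conjecture and applied them to quadratic
polynomials. Hindes~\cite{Hi} used Vojta's conjecture to get uniform
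results in quadratic families. The closest predecessor of
Theorem~\ref{thm:main} is the work of Bridy and Tucker~\cite{BT}. They
prove a finite index criterion for cubic polynomials from the $abc$
conjecture and Vojta's conjecture for blowups of $\PP^1\times\PP^1$, with
eventual stability as one of the conditions. See also~\cite{JKL}, and
see~\cite{BDGHT1} for unicritical polynomials. We follow these papers
in separating critical orbits by means of gcd bounds, which in turn
come from Silverman~\cite{Si05} and Huang~\cite{Hu}.

Jones and Levy~\cite{JL} conjectured that $(f,\beta)$ is eventually
stable whenever $\beta$ is not periodic, and they proved this under
conditions on the reduction of $f$ at a prime. Tucker and
Zhu~\cite{TZ} recently found a counterexample among conjugates of power
maps, which have finite postcritical set. Sookdeo~\cite{So} showed that
for wandering $\beta$, eventual stability follows from the dynamical
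Lehmer conjecture. His work also shows that if $(f,\beta)$ is
eventually stable, then only finitely many iterated preimages of
$\beta$ are $S$-integral relative to a given wandering point
(see~\cite{JL}). Thus Theorem~\ref{thm:main}(a) gives his conjecture on
integral points in backward orbits for the base points that it covers.

For maps with infinite postcritical set, the group $G$ was determined
in degree two by Pink~\cite{Pi}. A recent preprint~\cite{FT} treats
polynomials with wandering critical points. Equidistribution was
applied to a different problem about backward orbits, that of abelian
points, by Ferraguti and Pagano~\cite{FP}.

\section{Postcritical Points and Their Reductions}
\label{sec:notation}

It suffices to prove Theorem~\ref{thm:main} over a finite extension of
$K$, since a forward orbit meets $\PP^1(K)$ in a forward orbit or not at
all. So we assume that the critical points of $f$ are $K$-rational.
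Throughout the paper $\Pcal$ is infinite, and we use the following
notation.

\begin{itemize}
\item[$\Pcal_n$] the branch locus of $f^n$, that is, the set of
$f^j(c)$ with $c$ critical and $1\le j\le n$.
\item[$h,\hhat$] the absolute logarithmic height and the canonical
height of $f$. Thus $\hhat=h+O(1)$ and $\hhat\circ f=d\hhat$, and
$\hhat(x)>0$ exactly when $x$ is \emph{wandering}, i.e., has infinite
orbit.
\item[$\Phi$] the map $(f,f)$ on $\PP^1\times\PP^1$.
\item[$S$] a finite set of places of $K$, containing the archimedean
places and those of residue characteristic at most $d$, such that a
fixed homogeneous lift of $f$ has $S$-integral coefficients and
$S$-unit resultant.
\item[$I_\gP$] the inertia group in $\Gal(\Kbar/K)$ of a prime $\gP$ of
$\Kbar$.
\end{itemize}

Our statements hold for every such $S$, with constants depending on
$S$. Modulo a prime outside $S$, the map $f$ is separable of degree $d$,
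and its critical points are the reductions of those of $f$. Hence for
$\gP$ not above $S$ we have:
\begin{itemize}
\item[(R)] If $z\in f^{-n}(\beta)$ is congruent modulo $\gP$ to a
different point of $f^{-n}(\beta)$, then $f^j(z)\equiv c\pmod\gP$ for
some critical point $c$ and some $0\le j<n$.
\end{itemize}

Since $\Pcal$ is a finite union of orbits, only finitely many points
have two preimages in $\Pcal$. We fix $T>0$ larger than the canonical
heights of these points and of the critical values, and we set
\[
 \Fcal=\{p\in\Pcal:\hhat(p)\ge T\},\quad
 \Fcal^\circ=\{p\in\Fcal:\hhat(p)<dT\},\quad
 \Sigma=\Pcal\setminus\Fcal.
\]
The sets $\Fcal^\circ$ and $\Sigma$ are finite, and $\Fcal$ is the
disjoint union of the sets $f^j(\Fcal^\circ)$ for $j\ge0$. Induction on
$n$ gives:
\begin{itemize}
\item[(F)] If $p\in\Fcal$, then $f^n(p)\notin\Pcal_n$, and $p$ is the
only point of $\Pcal$ that $f^n$ sends to $f^n(p)$.
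\end{itemize}

\section{Heights, Discriminants, and Vojta's Conjecture}
\label{sec:heights}

Let $X$ be a smooth projective variety over a finite extension $K'$ of
$K$, with a model over the $S$-integers. For an effective divisor $D$
and a point $P\notin|D|$ with field of definition $L=K'(P)$, let
$(D\cdot P)$ be the arithmetic intersection ideal, as in~\cite{Si13}.
For a prime $\gp\notin S$ of $K$, put
\[
 \lambda_\gp(D,P)=\frac1{[L:\QQ]}\sum_{\gq\mid\gp}
 \ord_\gq(D\cdot P)\log N\gq,\qquad
 N_S(D,P)=\sum_{\gp\notin S}\lambda_\gp(D,P).
\]
Then $N_S(D,P)\le h_D(P)+O(1)$. Replacing each order by its minimum
with $1$ defines the truncated counting function $N_S^{(1)}(D,P)$.

\begin{definition}
Let $a\ne b$ be points of $\PP^1(K)$. A prime $\gp\notin S$ is a
\emph{simple divisor} of $(a\cdot b)$ if $\ord_\gp(a\cdot b)=1$. The
\emph{weight} of a set $\Acal$ of primes of $K$ is
\[
 \wt(\Acal)=\frac1{[K:\QQ]}\sum_{\gp\in\Acal}\log N\gp.
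\]
\end{definition}

For a finite extension $L/K$ with relative discriminant
$\mathfrak d_{L/K}$, put
\[
 \delta(L)=\frac1{[L:\QQ]}\sum_{\gp\notin S}
 \ord_\gp(\mathfrak d_{L/K})\log N\gp.
\]
The usual properties of the different give
\begin{equation}
\label{eq:delta}
 \delta(L)\le\delta(LL')\le\delta(L)+\delta(L').
\end{equation}
For extensions of bounded degree, $\delta$ differs by $O(1)$ from
Vojta's logarithmic discriminant.

\begin{conjecture}[Vojta \cite{Vo98}, {\cite[Conjecture~25.3(b)]{Vo11}}]
\label{conj:vojta}
Let $X$ be a smooth projective variety over a number field $K$, with
canonical divisor $K_X$. Let $D$ be a normal crossings divisor, possibly
zero, let $A$ be ample, and let $e\ge1$ and $\e>0$. There is a proper
Zariski closed set $X_0\subset X$ such that
\[
 N_S^{(1)}(D,P)+\delta\bigl(K(P)\bigr)\ge h_{K_X+D}(P)-\e h_A(P)-O(1)
\]
for all $P\in X(\Kbar)\setminus X_0$ with $[K(P):K]\le e$.
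\end{conjecture}

We use this for points of bounded degree on curves, and for rational
points on $\PP^1\times\PP^1$ and its blowups. The two lemmas below are
unconditional. The first is a canonical height form of the
discriminant inequality of Mahler and Silverman~\cite{Si84}.

\begin{lemma}
\label{lem:disc}
There is a constant $C$ such that every $x\in\PP^1(\Kbar)$ of degree
$D\ge2$ over $K$ satisfies
\[
 \delta\bigl(K(x)\bigr)\le2D\hhat(x)+C\log D.
\]
\end{lemma}

\begin{proof}
Let $g_v$ be the normalized Arakelov--Green function of $f$ at the place
$v$, and let $n_v=[K_v:\QQ_v]/[K:\QQ]$. Let $x_1,\ldots,x_D$ be the
conjugates of $x$. The product formula gives
\[
 \sum_v n_v\sum_{i\ne j}g_v(x_i,x_j)=2D(D-1)\hhat(x).
\]
Baker~\cite[Theorem~1.1]{Ba} proved that
$\sum_{i\ne j}g_v(z_i,z_j)\ge-C_vD\log D$ for any $D$ distinct points
$z_i$. We apply this at the places in $S$. At $\gp\notin S$, the function
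$g_\gp$ is the local intersection pairing. So the inner sum equals
$-\log|\Delta|_\gp$, where $\Delta$ is the discriminant of a
$\gp$-primitive binary form with roots $x_i$. Since
$\mathfrak d_{K(x)/K}$ divides $\Delta$ at $\gp$, the places outside $S$
contribute at least $D\,\delta(K(x))$.
\end{proof}

\begin{lemma}
\label{lem:mass}
Let $\pi:W\to\PP^1$ be a nonconstant map from a smooth projective
geometrically connected curve over $K'$. Suppose that $\pi$ extends to a
finite map from a smooth projective model over the $S$-integers. Let
$w\in W(K')$ and $\eta>0$. There is an $\e>0$ such that
\[
 N_S(w,y)\le\frac{\hhat(\pi(w))}{\deg\pi}+\eta
\]
for all but finitely many $y\in W(\Kbar)$ with $\hhat(\pi(y))\le\e$.
\end{lemma}

\begin{proof}
If not, the inequality fails along a sequence of distinct points $y_i$
with $\hhat(\pi(y_i))\to0$. Let $\bar L$ be the pullback by $\pi$ of
$\Ocal(1)$ with its canonical adelic metric. It is semipositive, its
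height function is $\hhat\circ\pi$, and $\bar L^2=0$. Let $\bar M$ be
$\Ocal(w)$ with a model metric that comes from the given model outside
$S$, and let $\varphi_v=-\log\|1\|_v$ for the section $1$ with divisor
$w$. Let $\mu_v=c_1(\bar L)_v/\deg\pi$, where $v$ runs over the places
of $K'$.

We use three results on small points
\cite{SUZ}, \cite{Yu}, \cite[\S\S1, 6]{CLT}. The Galois orbits of the
$y_i$ equidistribute with respect to $\mu_v$ at every place. The heights
$h_{\bar M}(y_i)$ converge to $\bar L\cdot\bar M/\deg\pi$. Finally, the
Mahler formula gives
\[
 \frac{\bar L\cdot\bar M}{\deg\pi}
 =\frac{\hhat(\pi(w))}{\deg\pi}+\sum_vn_v\int\varphi_v\,d\mu_v.
\]

Outside $S$, the measure $\mu_v$ is the point mass given by the special
fiber, where $\varphi_v$ vanishes. At a place above $S$, the function
$\varphi_v$ is continuous with values in $(-\infty,\infty]$. So the lower
limit of its averages over the conjugates of $y_i$ is at least
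$\int\varphi_v\,d\mu_v$. Subtracting these averages from
$h_{\bar M}(y_i)$ yields
$\limsup N_S(w,y_i)\le\hhat(\pi(w))/\deg\pi$, a contradiction.
\end{proof}

\section{Iterated Monodromy Groups}
\label{sec:img}

Nothing in this section depends on Vojta's conjecture. Let $\Omega$ be
the field generated over $\Kbar$ by the vertices of $\Tcal$. Thus
$G=\Gal(\Omega/\Kbar(t))$, and $\Omega/\Kbar(t)$ is unramified outside
$\Pcal$. Let $G[n]$ be the subgroup acting trivially on the $n$th level
$f^{-n}(t)$, and let $G_v$ be the stabilizer of a vertex $v$.

Let $\Omega_v$ be generated over $\Kbar$ by $v$ and its iterated
preimages. We fix a $\Kbar$-isomorphism $\Omega\cong\Omega_v$ taking $t$
to $v$. Restriction to $\Omega_v$ defines a surjection
\[
 G_v\longrightarrow G,\qquad g\longmapsto g|_v,
\]
and the vertices of level $n$ together give an injection
$G[n]\hookrightarrow G^{d^n}$.

\begin{definition}
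Let $Q_n$ be the closed normal subgroup of $G$ generated by all inertia
groups above points of $f^n(\Fcal)$. We write $Q=Q_0$.
\end{definition}

\begin{theorem}
\label{thm:structure}
The subgroup $Q$ is open in $G$ if and only if $f$ is not of Kummer type.
If $f$ is of Kummer type, then it has a periodic critical point that is
not a totally ramified fixed point.
\end{theorem}

\begin{example}
The polynomial $f=x^4+x^2$ has the wandering critical value $-1/4$. The
preimages of $t$ are $\pm u,\pm u'$, with $(uu')^2=-t$. It follows by
induction that $\Omega$ contains $t^{1/2^n}$ for every $n$, so $f$ is of
Kummer type.
\end{example}

We need two lemmas before giving the proof.

\begin{lemma}
\label{lem:product}
We have $Q_n\subset G[n]$, and the image of $Q_n$ in $G^{d^n}$ is
$Q^{d^n}$.
\end{lemma}

\begin{proof}
Let $I$ be the inertia group of a place of $\Omega$ above $f^n(p)$, where
$p\in\Fcal$. By~(F), we have $I\subset G[n]$, and exactly one vertex $v$
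of level $n$ takes a value in $\Pcal$ at this place, the value being
$p$. So $I|_v$ is an inertia group above $p$, and $I|_{v'}=1$ for
$v'\ne v$. Every $v$ and every inertia group above $p$ occur in this
way.
\end{proof}

For $v$ of level $n$, put $\Lambda_n=(Q\cap G_v)|_v$. This is a normal
subgroup of $G$, and it does not depend on $v$, because $G$ is transitive
on each level. Since $Q_1\subset Q$, Lemma~\ref{lem:product} gives
$Q=\Lambda_0\subset\Lambda_1\subset\cdots$.

\begin{lemma}
\label{lem:orbits}
The number of orbits of $Q$ on level $n$ and the index $[G:\Lambda_n]$
are both bounded for large $n$.
\end{lemma}

\begin{proof}
Fix $p=f^k(c)\in\Fcal$ with $c$ critical. Let $v$ have level $n\ge k$,
and put $L=\Kbar(v)\cap\Omega^Q$. By L\"uroth's theorem, $L$ corresponds
to a factorization $f^n=\alpha\circ\psi$. The number of orbits of $Q$ on
level $n$ is $[G:G_vQ]=\deg\alpha$. Write $b=\deg\psi$.

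The points of $f^{-(n-k)}(c)$ contribute at least $d^{n-k}$ to the
ramification divisor of $f^n$ above $p$. Since $\alpha$ is unramified
above $p$, all of this is ramification of $\psi$. The Riemann--Hurwitz
formula gives $2b\ge d^{n-k}$, so $\deg\alpha\le2d^k$.

The fixed field of $\Lambda_n$ in $\Omega_v$ is contained in
$\Omega^Q(v)$. It therefore has the form $M(v)$, where $M\subset\Omega^Q$
is Galois over $L$ with group $G/\Lambda_n$. Let $M'/L$ be a finite
Galois subextension, with branch points $s_j$ and ramification indices
$\nu_j$. No $s_j$ lies above $p$.

Since $\Lambda_n\supset Q$, the extension $M'(v)/\Kbar(v)$ is unramified
outside $\Sigma$. So every point of $\psi^{-1}(s_j)\setminus\Sigma$ has
multiplicity divisible by $\nu_j$. Riemann--Hurwitz for $\psi$ now gives
\[
 2b\ge b\sum_j(1-\nu_j^{-1})-\#\Sigma+d^{n-k}.
\]
If $d^{n-k}\ge2\#\Sigma$, then the number $\chi=2-\sum_j(1-\nu_j^{-1})$
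is at least $d^{-k}/2$. Riemann--Hurwitz for $M'/L$ gives
$\chi\,[M':L]\le2$. Hence $[G:\Lambda_n]\le4d^k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
If the local degrees of the maps $f^n$ above a point $p$ are unbounded,
then some backward orbit of $p$ passes twice through one critical
point. So the inertia groups above $p$ are finite unless $p$ belongs to
a periodic cycle containing a critical point.

Suppose that $Q$ is open. Then each $Q_n$ is open by
Lemma~\ref{lem:product}, and each is topologically generated by finite
groups. Every open subgroup contains some $Q_n$, so $f$ is not of Kummer
type. For the rest of the proof we suppose that $G/Q$ is infinite. By
Lemma~\ref{lem:orbits}, the groups $\Lambda_n$ are eventually equal to
an open subgroup $\Lambda$. Fix $n$ with $\Lambda_n=\Lambda$.

\emph{Step 1: $G/Q$ is virtually nilpotent, and $f$ is of Kummer type.}
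Let $A=Q\cap G[n]$. For each $v$ of level $n$, the group $A|_v$ has finite
index in $\Lambda$. So
\[
 B=\{g\in G[n]:g|_v\in A|_v\text{ for all $v$ of level $n$}\}
\]
is open. Let $B_v$ be the kernel of $g\mapsto g|_v$ on $B$, so that
$B=AB_v$. The iterated commutator of the $d^n$ normal subgroups $B_v$
lies in their intersection, which is trivial. Hence $B/A$ is nilpotent,
and it is an open subgroup of $G/Q$.

The group $G/Q$ is topologically finitely generated, because
$\Omega^Q/\Kbar(t)$ is unramified outside $\Sigma$. Its order involves
only primes up to $d$. It therefore has an open characteristic nilpotent
subgroup $U\subset\Lambda/Q$, and some Sylow subgroup $U_\ell$ is
infinite. An infinite finitely generated nilpotent pro-$\ell$ group maps
onto $\ZZ_\ell$, so $f$ is of Kummer type.

\emph{Step 2: $\Lambda$ itself maps onto $\ZZ_\ell$.} Let $\Lg$ be the
Lie algebra of the $\ell$-adic Lie group $U_\ell$. The group
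$\Gamma=\Gal(\Omega/K(t))$ acts on it by conjugation. The abelianization
$\Lg^{\mathrm{ab}}=U_\ell^{\mathrm{ab}}\otimes\QQ_\ell$ is a quotient of
$H_1(C,\QQ_\ell)$, where $C$ is the finite cover of
$\PP^1\setminus\Sigma$ defined by $U$. Let $V$ be the quotient of
$\Lg^{\mathrm{ab}}$ by the images of the inertia groups if that quotient
is nonzero, and let $V=\Lg^{\mathrm{ab}}$ otherwise. Let $\Lk$ be the
kernel of $\Lg\to V$.

Suppose that $\phi\in\Gamma$ acts on $\Kbar$ as a $q$-power Frobenius at
a prime of good reduction for $C$ not dividing $\ell$. By Weil's
theorem, its eigenvalues have complex absolute value $q$ on the inertia
part of $\Lg^{\mathrm{ab}}$, and $q^{1/2}$ on the quotient. So its
eigenvalues on $V$ have a common absolute value, which depends only on
$q$. Since $\Lg$ is nilpotent, its eigenvalues on $[\Lg,\Lg]$ are products
of two or more eigenvalues on $\Lg^{\mathrm{ab}}$. Thus all eigenvalues
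on $\Lk$ are strictly larger than those on $V$.

By Lemma~\ref{lem:product}, $G[n]/Q_n$ embeds in $(G/Q)^{d^n}$. Its
$\ell$-adic Lie algebra $\Lg_n$ fits into $\Gamma$-equivariant maps
\[
 \Lg\twoheadleftarrow\Lg_n\hookrightarrow\Lg^{d^n}.
\]
Take $\phi$ as above, and raise it to a power that fixes level $n$. Its
restrictions to the fields $\Omega_v$ all act on $\Kbar$ as $\phi$ does.
Comparing eigenvalues, we see that $\Lg_n\cap\Lk^{d^n}$ maps to zero in
$V$. So as a representation of $G$, the space $V$ is a subquotient of
$V^{d^n}=\Ind_{G_v}^GV$.

The group $G$ acts on these spaces through a finite quotient, and $Q$
acts trivially on $V$. Hence $\Ind_{G_v}^GV$ has a nonzero vector fixed
by $Q$. The coordinates of this vector are fixed by $\Lambda$. There is
therefore a nonzero $\Lambda$-invariant homomorphism $U\to\QQ_\ell$, and
the transfer extends it to $\Lambda/Q$.

\emph{Step 3: a periodic critical point.} Let $\theta:Y\to\PP^1$ be the
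cover with function field $\Omega^\Lambda$. If $u$ has level one, then
$(\Lambda\cap G_u)|_u=\Lambda_{n+1}=\Lambda$. So the copy of
$\Omega^\Lambda$ inside $\Omega_u$ is contained in $\Omega^\Lambda(u)$, and
the two fields are equal by comparison of degrees. This gives a map
$F:Y\to Y$ of degree $d$ with $\theta\circ F=f\circ\theta$.

The postcritical set of $F$ is infinite, because that of $f$ is. In
particular $Y\cong\PP^1$, and $F$ is not conjugate to $y^{\pm d}$. By
Step~2, $\Omega$ contains a $\ZZ_\ell$-extension of $\Kbar(Y)$ with
finitely many branch points. Since $Y\cong\PP^1$, this extension has
infinite inertia at two or more points. These lie above periodic cycles
that contain critical points. If the only such cycle were a totally
ramified fixed point, its preimage in $Y$ would be a finite completely
$F$-invariant set with at least two elements. Then $F$ would be conjugate
to $y^{\pm d}$, a contradiction.
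\end{proof}

\section{Primitive Divisors in Critical Orbits}
\label{sec:primdiv}

From now on we assume Conjecture~\ref{conj:vojta} in dimension at most
two. Our first estimate is uniform in the target $\beta$, which is why
we work on a surface.

\begin{proposition}
\label{prop:simple}
Let $p\in\Fcal$ and $\e>0$. There is a constant $C$ such that if
$\beta\in\PP^1(K)\setminus\Pcal$ and $d^n\ge C(h(\beta)+1)$, then the set
of simple divisors of $(f^n(p)\cdot\beta)$ has weight at least
$(1-\e)d^n\hhat(p)$.
\end{proposition}

\begin{proof}
Fix $r$ with $6d^{-r}<\e/2$, and put $u=f^{n-r}(p)$. The graph of $f^r$ is
a smooth divisor of type $(d^r,1)$ in $\PP^1\times\PP^1$. Its intersection
ideal with $(u,\beta)$ is $(f^n(p)\cdot\beta)$. So Vojta's conjecture
gives
\begin{equation}
\label{eq:graph}
 N_S^{(1)}\bigl(f^n(p),\beta\bigr)\ge(d^r-3)h(u)-3h(\beta)-O(1),
\end{equation}
unless $(u,\beta)$ lies in a fixed proper closed set.

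On each component of that set, other than lines
$\PP^1\times\{\beta_0\}$, we have $h(u)\ll h(\beta)+1$. This is impossible
when $C$ is large. For each of the finitely many remaining targets
$\beta_0\notin\Pcal$, Vojta's conjecture for the reduced divisor
$f^{-r}(\beta_0)$ on $\PP^1$ gives~\eqref{eq:graph} as well.

We also have $N_S(f^n(p),\beta)\le d^rh(u)+h(\beta)+O(1)$. The weight of
the simple divisors is therefore at least
\[
 2N_S^{(1)}-N_S\ge(d^r-6)h(u)-7h(\beta)-O(1).
\]
Since $h(u)=d^{n-r}\hhat(p)+O(1)$, the result follows for large $C$.
\end{proof}

The next lemma is unconditional, and it is used again in
Section~\ref{sec:stability}. For related results on preimages of the
diagonal see~\cite{BMS}, and for the dynamical Mordell--Lang problem
for $\Phi$ see~\cite{BGKT}.

\begin{lemma}
\label{lem:genus}
Let $Z\subset\PP^1\times\PP^1$ be an irreducible curve over $\Kbar$ with
both projections nonconstant. If $Z$ is not periodic under $\Phi$, then
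for all large $i$, every component of $\Phi^{-i}(Z)$ has geometric genus
at least two.
\end{lemma}

\begin{proof}
Suppose not. The image of a curve of genus at most one has genus at
most one. So K\"onig's lemma provides curves $Z=Z_0,Z_1,\ldots$ of genus
at most one with $\Phi(Z_{i+1})=Z_i$. We pass to their normalizations and
write $\xi_i,\eta_i$ for the coordinate functions on $Z_i$.

Let $c$ be a wandering critical point, and let $k\ge1$ be such that
$f^k(c)$ is not a branch value of $\eta_0$. Choose $\tilde z\in Z_k$ with
$\eta_k(\tilde z)=c$, and let $z$ be its image in $Z_0$. Then
$Z_k\to Z_0$ is ramified at $\tilde z$.

We claim that $\xi_0(z)\in\Pcal$. Otherwise every $f^i$ is unramified
above $\xi_0(z)$. At each point $w\in Z_i$ above $\tilde z$, the map
$\xi_i$ then has ramification index at least $2e(w/\tilde z)$. So its
ramification divisor has degree at least $\Delta_i=\deg(Z_i\to Z_k)$.
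Since $Z_i$ has genus at most one,
\[
 \Delta_i\le2\deg\xi_i=2d^{k-i}\Delta_i\deg\xi_k.
\]
This fails for large $i$, which proves the claim.

Thus for every large $k$, the curve $Z$ contains a point
$(f^{k'}(c'),f^k(c))$ with $c'$ critical. The heights of the two
coordinates are comparable on $Z$, so $c'$ is wandering and $k'-k$ is
bounded. By the pigeonhole principle, one infinite $\Phi$-orbit visits
$Z$ at a set of times of positive upper density. Some difference $q\ge1$
occurs infinitely often among these times. Then $Z\cap\Phi^{-q}(Z)$ is
infinite, so $\Phi^q(Z)=Z$.
\end{proof}

\begin{lemma}
\label{lem:gcd}
There is a finite set $\Ecal_0\subset\PP^1(K)$ with the following
property. Let $\beta\in\PP^1(K)\setminus(\Pcal\cup\Ecal_0)$, and let
$a,b\in\Pcal$ be wandering points with $f^n(a)\ne f^n(b)$ for all $n$.
Then
\[
 \sum_{\gp\notin S}\min\bigl\{\lambda_\gp(f^n(a),\beta),\,
 \lambda_\gp(f^n(b),\beta)\bigr\}=o(d^n).
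\]
\end{lemma}

\begin{proof}
Write $g_n$ for the sum, and put $z_n=\Phi^n(a,b)$. Suppose first that no
curve contains infinitely many $z_n$. Here we argue as
in~\cite{Hu,Si05}. Fix $r$ and blow up the scheme
$\Phi^{-r}(\beta,\beta)$, which is reduced because $\beta\notin\Pcal$. Let
$E$ be the exceptional divisor. Functoriality of local heights, followed
by Vojta's conjecture on the blowup with $D=0$, gives for large $n$
\[
 g_n\le h_E(z_{n-r})+O(1)
 \le3d^{n-r}\bigl(\hhat(a)+\hhat(b)\bigr)+O(1).
\]
Since $r$ is arbitrary, $g_n=o(d^n)$.

Now suppose that an irreducible curve $Z$ contains infinitely many $z_n$.
For every $i$, some component of $\Phi^{-i}(Z)$ has infinitely many
$K$-points. By Faltings's theorem and Lemma~\ref{lem:genus}, $Z$ is
periodic. Let $Z(a,b)$ be the union of the curves in its cycle. It
contains all but finitely many $z_n$, each component contains infinitely
many, and no component is the diagonal. If $(\beta,\beta)\notin Z(a,b)$,
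then $g_n$ is bounded, as one sees by evaluating an equation of $Z(a,b)$
at $(\beta,\beta)$.

It remains to show that only finitely many $\beta\in\PP^1(K)$ satisfy
$(\beta,\beta)\in Z(a,b)$ for some pair $(a,b)$. By Northcott's theorem
we may assume that $\hhat(\beta)>0$. Let $Z'$ be a component through
$(\beta,\beta)$, with projections of degrees $m_1$ and $m_2$. For
$(x,y)\in Z'$ of large height we have $m_2h(x)-m_1h(y)=o(h(x))$. Applying
this along orbits in the periodic curve $Z'$ gives
\[
 m_2\hhat(x)=m_1\hhat(y)\quad\text{for all $(x,y)\in Z'$.}
\]
Hence $m_1=m_2$, and then $\hhat(a)=\hhat(b)$. So for large $n$, both
coordinates of $z_n$ lie in the same set $f^j(\Fcal^\circ)$. It follows
that $Z(a,b)=Z(a',b')$ for some $a',b'\in\Fcal^\circ$. There are finitely
many such curves, and each meets the diagonal in a finite set.
\end{proof}

\begin{theorem}
\label{thm:primitive}
Let $\beta\in\PP^1(K)\setminus(\Pcal\cup\Ecal_0)$, let $p\in\Fcal$, and let
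$m\ge1$. Let $\Acal_n$ be the set of simple divisors of
$(f^n(p)\cdot\beta)$ that do not divide $(p'\cdot\beta)$ for any
$p'\in\Pcal_{n+m}\setminus\{f^n(p)\}$. Then
\[
 \wt(\Acal_n)\ge\bigl(1-o(1)\bigr)d^n\hhat(p)
 \quad\text{as $n\to\infty$.}
\]
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:simple}, we need only show that the discarded
primes have weight $o(d^n)$. Fix $J\ge1$. The points $p'\in\Pcal_{n-J}$
account for weight at most
\[
 \sum_{p'\in\Pcal_{n-J}}\bigl(h(p')+h(\beta)+\log2\bigr)=O(d^{n-J}+n),
\]
where the implied constant is independent of $J$.

For large $n$, each remaining $p'$ is $f^{n-J}(b)$ for a wandering point
$b$ of the finite set $\Pcal_{J+m}$. Put $a=f^J(p)$. If $f^i(a)=f^i(b)$ for
some $i$, then $p'=f^n(p)$ for large $n$, and this point is not being
considered. Otherwise Lemma~\ref{lem:gcd} shows that $p'$ accounts for
weight $o(d^n)$. Now let $J\to\infty$.
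\end{proof}

\section{From Prime Divisors to Inertia Groups}
\label{sec:inertia}

Fix $m\ge1$, and let $\pi:W\to\PP^1$ be the cover with function field
$\Kbar(f^{-m}(t))$. It is Galois with group $G/G[m]$ and is unramified
outside $\Pcal_m$. The image of $Q$ in $G/G[m]$ is generated by the
stabilizers of the points of the finite set
\[
 W^*=\pi^{-1}(\Fcal\cap\Pcal_m).
\]

The vertices $u$ of level at most $m$ are rational functions on $W$. Let
$K'/K$ be a finite extension over which the curve $W$, these functions,
the deck transformations, and the points of $W^*$ are all defined. We
enlarge $S$ so that $K'/K$ is unramified outside $S$, and so that $\pi$
and the deck transformations extend to a model as in
Lemma~\ref{lem:mass}.

The next proposition says that the simple divisors realize every
inertia group above $\Fcal$, and not merely one in each conjugacy class.

\begin{proposition}
\label{prop:inertia}
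For every $\kappa>0$ there is an $\e>0$ with the following property. Let
$w\in W^*$ and $p=\pi(w)$, let $\beta\in\PP^1(K)\setminus\Pcal$, and let
$x\in f^{-n}(\beta)$. Let $\Acal$ be a set of simple divisors of
$(f^n(p)\cdot\beta)$. Assume that
\[
 h(\beta)+1\le\e d^n,\quad [K(x):K]\ge\kappa d^n,\quad
 \wt(\Acal)\ge(1-\e)d^n\hhat(p).
\]
Then for each $y\in\pi^{-1}(x)$ there is a prime $\gP$ of $\Kbar$, lying
above a prime in $\Acal$, such that\textup:
\begin{enumerate}
\item[\upshape(a)] $y\equiv w\pmod\gP$.
\item[\upshape(b)] For every $\gamma\in G/G[m]$ fixing $w$, there is a
$\sigma\in I_\gP$ with $\sigma(y)=\gamma(y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $W^*$ is finite, we may fix $w$. Let $\Ycal$ be the fiber of
$f^n\circ\pi$ above $\beta$. It is reduced, so $\#\Ycal=d^n\deg\pi$. For
$\gP$ above $\gp\notin S$, normalize $\ord_\gP$ to extend $\ord_\gp$. The
map $f^n\circ\pi$ is finite and flat over the $S$-integers, so the
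projection formula gives
\begin{equation}
\label{eq:projection}
 \sum_{y'\in\Ycal}\ord_\gP(w\cdot y')
 =\ord_\gp\bigl(f^n(p)\cdot\beta\bigr).
\end{equation}
Put $\mu=\hhat(p)/\deg\pi>0$. Summing over $\Acal$, we obtain
\begin{equation}
\label{eq:total}
 \sum_{y'\in\Ycal}\sum_{\gp\in\Acal}\lambda_\gp(w,y')=\wt(\Acal)
 \ge(1-\e)\mu\,\#\Ycal.
\end{equation}

Suppose that no prime above $\Acal$ satisfies~(a). Then the inner sum
vanishes for $y'=y$, and hence for all conjugates of $y$ over $K'$. These
form a proportion at least $\kappa'=\kappa/([K':K]\deg\pi)$ of $\Ycal$.

Every $y'\in\Ycal$ has $\hhat(\pi(y'))=d^{-n}\hhat(\beta)=O(\e)$. Apply
Lemma~\ref{lem:mass} with $\eta=\kappa'\mu/2$. For small $\e$, it gives
$N_S(w,y')\le\mu+\eta$ outside a finite set that does not depend on $\e$,
$\beta$, or $n$. So the left side of~\eqref{eq:total} is at most
\[
 (1-\kappa')(\mu+\eta)\#\Ycal+O(1)\le(1-\kappa'/2)\mu\,\#\Ycal+O(1).
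\]
Since $\#\Ycal\ge1/\e$, this contradicts~\eqref{eq:total} for small $\e$.
Thus some $\gP$ satisfies~(a).

For this $\gP$, the right side of~\eqref{eq:projection} equals $1$. The
group $I_\gP$ fixes $K'$, and it permutes the points of $\Ycal$ that are
congruent to $w$. Each of its orbits on these points contributes a
positive integer to the left side. Indeed, the contribution is the
valuation of a norm to the fixed field of $I_\gP$, and that field has
value group $\ZZ$. So there is only one orbit. If $\gamma$ fixes $w$, then
$\gamma(y)$ lies in $\Ycal$ and is congruent to $w$. This proves~(b).
\end{proof}

\section{Eventual Stability}
\label{sec:stability}

The following theorem is the heart of the paper. Its constant $\kappa$
is independent of the base point.

\begin{theorem}
\label{thm:degree}
There are constants $B,\kappa>0$, depending only on $f$ and $K$, with the
following property. Let $\beta\in\PP^1(K)\setminus\Pcal$ satisfy
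$\hhat(\beta)>B$, and let $\beta=x_0,x_1,x_2,\ldots$ satisfy
$f(x_{n+1})=x_n$. If $x_1\notin\PP^1(K)$, then
\[
 [K(x_n):K]\ge\kappa d^n\quad\text{for all $n\ge0$.}
\]
\end{theorem}

\begin{proof}
Put $D_n=[K(x_n):K]$. The fields $K(x_n)$ increase with $n$, and the
ratios $D_n/d^n$ do not increase. The constants $c_1,c_2,c_3$ below are
positive and depend only on $f$ and $K$.

\emph{Step 1: small $n$.} A component of the curve $f(X)=f(Y)$ other than
the diagonal is mapped by $\Phi$ to the diagonal, so it is not periodic.
Its projections are nonconstant. By Lemma~\ref{lem:genus} we can fix $i$
so that for each such component $Z$, all components of $\Phi^{-i}(Z)$
have genus at least two.

Choose $\tau\in\Gal(\Kbar/K)$ with $\tau(x_1)\ne x_1$. The point
\[
 P=\bigl(x_{i+1},\tau(x_{i+1})\bigr)
\]
lies on one of these finitely many curves of genus at least two, and it
has degree at most $d^{2i+2}$ over $K$. If $B$ is large, then $P$ is a
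nonsingular point of that curve. The canonical divisor of the
normalization is ample. So Vojta's conjecture with $D=0$, applied over
a field of definition of the curve, gives
\[
 d^{-i-1}\hhat(\beta)=\hhat(x_{i+1})\ll\delta\bigl(K(P)\bigr)+1
 \le2\delta\bigl(K(x_{i+1})\bigr)+1.
\]
Using~\eqref{eq:delta} and Lemma~\ref{lem:disc}, we find that for all
$n>i$,
\[
 c_1\hhat(\beta)-c_2\le\delta\bigl(K(x_n)\bigr)
 \le2D_nd^{-n}\hhat(\beta)+c_3n.
\]
Put $\kappa=\min\{c_1/4,1\}$. We conclude that
\begin{equation}
\label{eq:small}
 D_n\ge\kappa d^n\quad\text{if $n>i$ and
 $c_2+c_3n\le\tfrac12c_1\hhat(\beta)$.}
\end{equation}

\emph{Step 2: large $n$.} The number of orbits of $Q$ on level $n$ is
nondecreasing, and it is bounded by Lemma~\ref{lem:orbits}. Fix $m$ such
that it is the same on levels $m-1$ and $m$. Then any two vertices of
level $m$ with the same image under $f$ lie in one $Q$-orbit. We use the
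cover $W$ of Section~\ref{sec:inertia} for this $m$, and we claim that
there is a constant $C=C(f,K)$ such that
\begin{equation}
\label{eq:large}
 d^n\ge C\bigl(h(\beta)+1\bigr)\ \text{ and }\ D_n\ge\kappa d^n
 \quad\Longrightarrow\quad D_{n+m}=dD_{n+m-1}.
\end{equation}

Take $\e$ from Proposition~\ref{prop:inertia}. Then take $C\ge1/\e$ large
enough for Proposition~\ref{prop:simple} to apply, with this $\e$, to
every $p\in\Fcal\cap\Pcal_m$. Under the hypotheses of~\eqref{eq:large},
Proposition~\ref{prop:inertia} applies to $x_n$, with $\Acal$ the set of
all simple divisors. So for every $y\in\pi^{-1}(x_n)$ and every $\gamma$
fixing a point of $W^*$, the points $y$ and $\gamma(y)$ are conjugate over
$K'$. These elements $\gamma$ generate the image of $Q$, so the same holds
for all $\gamma\in Q$.

Fix $y\in\pi^{-1}(x_n)$. The map $u\mapsto u(y)$ is a bijection from level
$m$ of $\Tcal$ to $f^{-m}(x_n)$, and $u(\gamma(y))=(\gamma^{-1}u)(y)$. So
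vertices in one $Q$-orbit give conjugate points. By the choice of $m$,
all $d$ preimages of $x_{n+m-1}$ are conjugate to $x_{n+m}$ over $K$. This
proves~\eqref{eq:large}.

\emph{Step 3: the ranges overlap.} Let $n_0$ be the least integer greater
than $i$ with $d^{n_0}\ge C(h(\beta)+1)$. Then $n_0=O(\log\hhat(\beta))$.
So if $B$ is large, \eqref{eq:small} applies to $n=n_0+m$. By
monotonicity, $D_n\ge\kappa d^n$ for all $n\le n_0+m$.
Applying~\eqref{eq:large} successively to $n=n_0+1,n_0+2,\ldots$ extends
this inequality to all $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(a)}]
Let $\Ecal$ consist of the critical points, the set $\Ecal_0$ of
Lemma~\ref{lem:gcd}, and the points of $\PP^1(K)$ of canonical height at
most $B$. Let $\beta$ lie outside the forward orbits of $\Ecal$. Then each
$K$-rational iterated preimage of $\beta$, including $\beta$ itself, lies
outside $\Pcal$ and has canonical height greater than $B$. In particular,
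such preimages occur only up to some level $j_0$.

Given $x\in f^{-n}(\beta)$, let $\beta'$ be the first $K$-rational point
among $x,f(x),\ldots,f^n(x)$. If $\beta'=x$, then $n\le j_0$. Otherwise
Theorem~\ref{thm:degree} applies to a backward orbit of $\beta'$ through
$x$. In both cases $[K(x):K]\ge\kappa d^{n-j_0}$.
\end{proof}

\section{The Open Image Theorem}
\label{sec:open}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(b)}]
Let $\Ecal$ and $\beta$ be as in the proof of~(a). Fix a place of $\Omega$
above $t=\beta$, and use it to identify $\Tcal$ with the tree of preimages
of $\beta$.

Let $K^c$ be the algebraic closure of $K$ in the field generated over
$K(t)$ by the vertices of $\Tcal$. Then $\Gar/G=\Gal(K^c/K)$, and
$\Gal(\Kbar/K)$ maps onto this quotient by restriction. So it suffices to
prove that $H=H_\beta\cap G$ is open in $G$.

For $\gp\notin S$, the reduction of $f^n$ is separable of degree $d^n$. So
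the Gauss valuation of $K(t)$ at $\gp$ is unramified in $K(f^{-n}(t))$,
and $K^c/K$ is unramified at $\gp$. Consequently $I_\gP$ acts on $\Tcal$
through $H$ whenever $\gP$ is not above $S$.

By Theorem~\ref{thm:structure}, we can fix $m$ with $G[m-1]\subset Q$. We
use the cover $W$ for this $m$, and we claim that
\begin{equation}
\label{eq:approx}
 Q_n\subset H\cdot G[n+m]\quad\text{for all sufficiently large $n$.}
\end{equation}
Let $v$ be a vertex of level $n$, let $w\in W^*$, and let
$\gamma\in G/G[m]$ fix $w$. By Lemma~\ref{lem:product}, it is enough to
find an element of $H$ whose action on level $n+m$ is given by
$\gamma^{-1}$ above $v$ and is trivial elsewhere.

Let $x\in f^{-n}(\beta)$ correspond to $v$. Our place, restricted to
$\Omega_v\cong\Omega$, determines a point $y\in\pi^{-1}(x)$. Put
$p=\pi(w)$, and let $\Acal_n$ be the set of primitive divisors in
Theorem~\ref{thm:primitive}. That theorem and part~(a) show that
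Proposition~\ref{prop:inertia} applies, with $\kappa=\kappa_\beta$ and
$\Acal=\Acal_n$, once $n$ exceeds a bound independent of $v$ and $w$. We
obtain a prime $\gP$ above $\Acal_n$ and an element $\sigma\in I_\gP$ with
\[
 x\equiv p\pmod\gP\qquad\text{and}\qquad\sigma(y)=\gamma(y).
\]
For each vertex $u$ of level at most $m$, we have
$\sigma(u(y))=(\gamma^{-1}u)(y)$. So $\sigma$ acts as required above $v$.

Suppose that $\sigma$ moves a point $z\in f^{-(n+m)}(\beta)$. Since
$\sigma(z)\equiv z$, property~(R) gives $f^j(z)\equiv c$ for some critical
point $c$ and some $0\le j<n+m$. Then $\beta\equiv f^{n+m-j}(c)$, and the
definition of $\Acal_n$ forces
\[
 f^{n+m-j}(c)=f^n(p).
\]
By~(F), we have $j<m$ and $f^{m-j}(c)=p$. Hence $f^n(z)\equiv p\equiv x$.
But $\beta$ is not congruent to any point of $\Pcal_n$, so by~(R) the
points of $f^{-n}(\beta)$ have distinct reductions. Therefore $f^n(z)=x$,
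and $z$ lies above $v$. This proves~\eqref{eq:approx}.

Finally, if $g\in G[n+m]$, then $g|_v\in G[m-1]\subset Q$ for every $v$ of
level $n+1$. So $G[n+m]\subset Q_{n+1}$ by Lemma~\ref{lem:product}. Now
\eqref{eq:approx} gives $Q_n\subset HQ_{n+1}$ for all large $n$. Iterating,
we find that for one large $n$,
\[
 Q_n\subset\bigcap_{j\ge n}HQ_j\subset\bigcap_{j\ge n}H\cdot G[j]=H,
\]
because $H$ is closed. Thus $H$ contains the open subgroup $G[n+m]$.
\end{proof}

\section{The Remaining Base Points and Maps of Kummer Type}
\label{sec:questions}

Step~2 in the proof of Theorem~\ref{thm:degree} works for every
$\beta\notin\Pcal$ and every $\kappa>0$, but the level at which it starts
depends on $\kappa$. The large height of $\beta$ is used only to reach
that level while the degree is still at least $\kappa d^n$. For a base
point of small height we cannot rule out that $D_n/d^n$ decreases too
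quickly for this ever to happen.

\begin{question}
Let $f$ have infinite postcritical set. Does Vojta's conjecture imply
that $(f,\beta)$ is eventually stable for every nonperiodic $\beta$?
\end{question}

For a map of Kummer type, the groups $G/Q_n$ are infinite and virtually
nilpotent, and multiplicative relations begin to matter. For instance,
if $f=x^4+x^2$ and $\beta$ is a root of unity, then the tower generated
by the roots $t^{1/2^n}$ specializes to a cyclotomic tower. Primitive
divisors of wandering critical orbits do not detect this.

\begin{question}
Does Theorem~\ref{thm:main}(b) remain true for maps of Kummer type?
\end{question}

\end{document}
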